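\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\kbar}{\bar{K}}
\newcommand{\okey}{\mathcal{O}_K}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bY}{\mathbb{Y}}
\newcommand{\cL}{\mathcal{L}}
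\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fF}{\mathfrak{F}}

\begin{document}

\title[Geometric realization of torsion crystalline representations]
{On the geometric realization of torsion crystalline representations
with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite unramified extension of $\bQ_p$ and $r$ be an integer
with $2\leq r\leq p-2$. We prove that every torsion crystalline
representation of $G_K$ with Hodge--Tate weights in $\{0,\ldots,r\}$ is a
quotient of two lattices in the $r$-th \'etale cohomology of a smooth
projective $\okey$-scheme of relative dimension $r$. This is a converse to
the comparison theorem of Fontaine--Messing. For ordinary representations
and odd $p$, we obtain the same conclusion with no upper bound on $r$ or on
the ramification of $K$.
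\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $K$ be a finite extension of $\bQ_p$, with ring
of integers $\okey$, residue field $k$ and absolute ramification index $e$.
We write $G_K$ for its absolute Galois group and $I$ for the inertia
subgroup. Hodge--Tate weights are normalized so that $\bQ_p(-1)$ has weight
one. A \emph{torsion crystalline representation with weights in
$\{0,\ldots,r\}$} is a quotient $\cL/\cL'$ of two $G_K$-stable lattices in a
crystalline representation with weights in this set.

The basic examples come from $H^r(X_{\kbar},\bQ_p)$ for a proper smooth
$\okey$-scheme $X$, and it is for these that Fontaine conjectured a
ramification bound in \cite{Fo1}. For $e=1$ and $r\leq p-2$, the bound was
established by Fontaine and Abrashkin (\cite{Fo2}, \cite{Ab1}, \cite{Ab2}).
Their proofs use geometry only through the theorem of Fontaine--Messing
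(\cite{FM}), by which the torsion cohomology of $X$ is described by a
Fontaine--Laffaille module (\cite{FL}). The later bounds of Hattori
(\cite{Ha}) and Caruso--Liu (\cite{CL}) likewise concern abstract torsion
representations. It is thus natural to ask whether anything is lost in
passing from geometry to these abstract objects: does the cohomology of a
variety with good reduction obey constraints which integral $p$-adic Hodge
theory does not see? The distinction between the abstract and the geometric
notion is discussed, for example, in the introduction of \cite{Co}.

For $r=1$ nothing is lost, by Raynaud's theorem that a finite flat
commutative group scheme over $\okey$ embeds in a projective abelian scheme
(\cite[Th\'eor\`eme 3.1.1]{BBM}). For $r\geq 2$ there is no similar
representing object. Moreover, because of Griffiths transversality, one
cannot move the Hodge filtration in an arbitrary direction by deforming a
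variety. Our main theorem shows that nevertheless nothing is lost in the
whole Fontaine--Laffaille range.

\begin{thm}\label{main}
Suppose that $e=1$ and $2\leq r\leq p-2$. For a finite $\bZ_p$-module $T$
with a continuous $G_K$-action, the following are equivalent.
\begin{enumerate}
\item $T$ is torsion crystalline with weights in $\{0,\ldots,r\}$.
\item $T\simeq\cL/\cL'$ for $G_K$-stable lattices $\cL\supseteq\cL'$ in
$H^r(X_{\kbar},\bQ_p)$, where $X$ is a smooth projective $\okey$-scheme of
relative dimension $r$.
\item $T$ is a subquotient of $H^r(X_{\kbar},\bZ/p^n\bZ)$ for some $n$ and
some proper smooth $\okey$-scheme $X$.
\end{enumerate}
\end{thm}

The new assertion is (1)$\Rightarrow$(2). Here $X$ is not required to be
geometrically connected. It follows that any ramification bound for the
modules in (2) also holds for those in (1). In particular, Fontaine's bound
for $p$-torsion modules is attained by a variety with good reduction (Remark
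\ref{sharp}).

We deduce Theorem \ref{main} from a statement which is valid for any $e$ and
any $r\geq 2$.

\begin{thm}\label{general}
Let $r\geq 2$. For $1\leq i\leq r$, let $C_i$ be the smooth projective curve
$y_i^2=F_i(x_i)$, where $F_i\in\okey[x_i]$ is monic of even degree at least
four and has separable reduction. Let $V$ be a crystalline representation of
$G_K$ such that every composition factor of $V|_I$ is a composition factor
of
\[
M=H^1(C_{1,\kbar},\bQ_p)\otimes\cdots\otimes H^1(C_{r,\kbar},\bQ_p)
\]
as an $I$-module. Then every quotient of two $G_K$-stable lattices in $V$
satisfies condition $(2)$ of Theorem \ref{main}.
\end{thm}

\begin{cor}\label{cor}
Let $r\geq2$ and $V$ be a crystalline representation with weights in
$\{0,\ldots,r\}$. The conclusion of Theorem \ref{general} holds in the
following cases.
\begin{enumerate}
\item $V$ is ordinary, that is, the composition factors of $V|_I$ are Tate
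twists of $\bQ_p$.
\item $e=1$, and $V$ has coefficients in a finite extension of $\bQ_p$ and
becomes diagonalizable over a finite unramified extension of $K$.
\end{enumerate}
\end{cor}

As in \cite[Section 1.4]{BGGT}, diagonalizable means that a lattice lies on
the same irreducible component of a crystalline lifting ring as a sum of
characters. We do not settle the general case when $e>1$ or $r\geq p-1$.

For the proof, we construct a one-parameter family of $r$-dimensional
varieties mapping to a fixed curve. A direct summand of its cohomology
consists of a constant part containing $M$ and an ordinary part. We twist it
by a unipotent $p$-adic local system lifted from the special fiber of the
curve. Modulo $p^n$ this only amounts to taking finite \'etale covers, so the
dimension and the good reduction are preserved. The twist creates extensions
between copies of $M$ and of the ordinary part, and commutators in the
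monodromy group connect the copies of $M$ with each other in all directions.
Since the varying part is ordinary, the property of being a $p$-adic limit of
geometric representations is a Zariski closed condition on the Hodge
filtration. Hence it holds on the Zariski closure of the period map, which is
not subject to Griffiths transversality. To bound this closure from below by
monodromy, we follow Lawrence--Venkatesh (\cite{LV}). Twisting by local
systems to enlarge monodromy was used, for a different purpose, by
Lawrence--Sawin (\cite{LS}).

\section{Approximable representations}

In this section, we express condition (2) in terms of an ideal and study how
it depends on the Hodge filtration. From now on we fix $r\geq 2$.

Let $\breve{K}$ be the completed maximal unramified extension of $K$, so that
$I=G_{\breve{K}}$. Put $\Lambda=\bZ_p[[I]]$. Let $\fa\subseteq\Lambda$ be the
intersection of the annihilators of $H^r(X_{\kbar},\bQ_p)$, where $X$ runs
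over the smooth projective $\okey$-schemes of relative dimension $r$. We call
a $\Lambda$-module \emph{approximable} if it is killed by $\fa$. This
property passes to subquotients. It does not change when $K$ is replaced by a
finite unramified extension $K'$, since a smooth projective
$\mathcal{O}_{K'}$-scheme is also smooth and projective over $\okey$. We will
make such extensions freely.

\begin{lem}\label{ann}
A finite $\bZ_p$-module $T$ with a continuous $G_K$-action satisfies
condition $(2)$ of Theorem \ref{main} if it is approximable.
\end{lem}
\begin{proof}
The annihilators defining $\fa$ are closed, and they form a directed family
since we may take disjoint unions. The annihilator of $T$ is open. By
compactness, it contains the annihilator $\fa_X$ of a single
$H^r(X_{\kbar},\bQ_p)$. Now $T$ is a quotient of a finite sum of copies of
$\Lambda/\fa_X$, and $\Lambda/\fa_X$ embeds in a finite sum of copies of
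$H^r(X_{\kbar},\bQ_p)$. Replacing $X$ by a disjoint union of copies of $X$,
we see that $T$ is an $I$-subquotient of $\cL/p^n\cL$ for some $n$ and some
$G_K$-stable lattice $\cL$ in $H^r(X_{\kbar},\bQ_p)$.

Choose a finite unramified extension $K'$ such that $G_{K'}$ and $I$ have the
same image in $\Aut(T)\times\Aut(\cL/p^n\cL)$. Then
$T\subseteq\Ind_{G_{K'}}^{G_K}T$ is a $G_K$-subquotient of
$\Ind_{G_{K'}}^{G_K}(\cL/p^n\cL)$. The lattice $\Ind_{G_{K'}}^{G_K}\cL$ lies
in the cohomology of the $\okey$-scheme $X\otimes\mathcal{O}_{K'}$, and the
lemma follows.
\end{proof}

Let $(D,F)$ be an admissible filtered $\varphi$-module over $\breve{K}$ with
jumps in $\{0,\ldots,r\}$, and $V(D,F)$ be the associated representation of
$I$. Consider the Banach representations
\[
\bX=(B_{\mathrm{crys}}^{+}\otimes D)^{\varphi=p^r}(-r),\qquad
\bY=((B_{\mathrm{dR}}^{+}/\Fil^r)\otimes D_{\breve{K}})(-r),
\]
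which do not depend on $F$. The fundamental exact sequence
(\cite{CF}, \cite[Section 5]{CN}) reads
\begin{equation}\label{fund}
0\to V(D,F)\to\bX\to\bY/\Fil^r_F\to 0,
\end{equation}
where $\Fil_F$ denotes the tensor product filtration.

\begin{lem}\label{limit}
Let $g_m\in GL(D_{\breve{K}})$ tend to $1$. If each $g_mF$ is admissible and
each $V(D,g_mF)$ is approximable, then $V(D,F)$ is approximable.
\end{lem}
\begin{proof}
Let $\theta$ be the surjection in \eqref{fund} and $\theta'$ be a continuous
linear section of it. Then $V(D,g_mF)$ is the kernel of the map
$\theta_m:\bX\to\bY/\Fil^r_F$ obtained by inserting the automorphism
$g_m^{-1}$ of $\bY$. We have $\theta_m\to\theta$ in the operator norm, so
$\theta_m\theta'$ is invertible for large $m$. Any $x\in V(D,F)$ is thus the
limit of the elements $x-\theta'(\theta_m\theta')^{-1}\theta_mx$ of
$V(D,g_mF)$. Since $\Lambda$ acts continuously on $\bX$, the ideal $\fa$
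kills $x$.
\end{proof}

Next let $E$ be a finite extension of $\bQ_p$ and $D$ be a $\varphi$-module
over $K$ with coefficients in $E$. Suppose that we are given a flag of
$\varphi$-submodules of $D$, and on each graded piece an admissible
filtration with jumps in $\{0,\ldots,r\}$. Let $\fF$ be the $E$-variety of
filtrations of the $K\otimes_{\bQ_p}E$-module $D_K$ which induce the given
ones on the graded pieces. It is a single orbit, in a flag variety, of the
unipotent group of automorphisms of $D_K$ which preserve the flag and act
trivially on its graded pieces. All the points of $\fF(E)$ are admissible.

\begin{lem}\label{family}
There exists a vector bundle $\cV$ on $\fF$ with a linear action of $\Lambda$
whose fiber at $F\in\fF(E)$ is $V(D,F)$. Its formation is compatible with
isomorphisms and direct sums of the given data.
\end{lem}
\begin{proof}
Let $R$ be the coordinate ring of $\fF$. Using the universal filtration, put
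\[
\cV=\Ker(\bX\otimes_ER\to(\bY\otimes_ER)/\Fil^r).
\]
The orbit map of a unipotent group has a section. Thus the universal
filtration is $gF_0$ for some $F_0\in\fF(E)$ and some $R$-valued point $g$ of
the unipotent group. After composing with $g^{-1}$, the map above becomes an
$R$-linear map
\[
\bX\otimes_ER\to(\bY/\Fil^r_{F_0})\otimes_ER.
\]
It respects the flag, and on the graded pieces it is the scalar extension of
the surjections \eqref{fund}. Hence it is a split surjection, and its kernel
is finite free and commutes with base change.
\end{proof}

We write $\fF^{\fa}$ for the locus where $\fa$ acts on the fiber of $\cV$ as
zero. It is Zariski closed in $\fF$.

\section{A family of double covers}\label{construction}

For $1\leq i\leq r$, let $h_i=P_i/Q_i$, where $P_i,Q_i\in\okey[x_i]$ are
monic of the same degree at least two and $P_iQ_i$ is a product of linear
factors with distinct reductions. Let $C_i$ be the curve $y_i^2=h_i(x_i)$ and
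$M$ be the tensor product of their first cohomology groups.

The divisor of the function
\[
t=h_1(x_1)\cdots h_r(x_r)
\]
on $(\bP^1_{\okey})^r$ has relative simple normal crossings and
multiplicities $\pm1$. We blow up, one after another, the intersections of a
zero component with a polar component. The exceptional divisors have
multiplicity zero. Thus $t$ becomes a morphism $P'\to\bP^1$ whose fibers over
$0$ and $\infty$ are reduced with simple normal crossings. Next we blow up,
one after another, the intersections of two components of multiplicity
$\pm1$. These exceptional divisors have multiplicity $\pm2$, and on the
resulting scheme $P$ the components of odd multiplicity are disjoint. Hence
the normalization $Y$ of $P$ in the extension $y^2=t$ is smooth and
projective over $\okey$, and $y$ is a morphism $Y\to\bP^1$. Note that $P$ and
$P'$ coincide over $\bG_m$.

On both the generic and the special fiber, the critical points of $t$ over
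$\bG_m$ are the tuples $(c_1,\ldots,c_r)$, where $c_i$ is a critical point of
$h_i$. Indeed, $d\log t$ is nowhere zero as a logarithmic form along the
divisor of $t$, and this persists under blow-ups of strata. In particular
there are only finitely many critical points.

Let $f\in\okey[\xi]$ be monic of degree $2g\geq 2$, such that $\xi f(\xi)$
has separable reduction and $t$ is smooth over the roots of the reduction of
$f$. Consider the smooth projective curves
\[
B:\ w^2=f(z^2),\qquad C:\ v^2=\xi f(\xi),\qquad C':\ w^2=f(\xi).
\]
The map $B\to C$ given by $\xi=z^2$ and $v=zw$ is an \'etale double cover.
Let $\eta$ be the corresponding local system of rank one on $C$. For
$s\in\bG_m$, put
\[
X_s=\{y=sz\}\subseteq Y\times B.
\]
This is smooth wherever $z:B\to\bP^1$ is \'etale or $y:Y\to\bP^1$ is smooth.
In particular, for $s\in1+p\okey$ it is a smooth projective $\okey$-scheme of
relative dimension $r$.

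Let $\alpha$ be the involution of $X_s$ changing the signs of $y$ and $z$,
and $\beta$ be the one changing the sign of $w$. We have
\[
X_s/\beta=Y,\qquad X_s/\alpha=\{t=s^2\xi\}\subseteq P\times C'.
\]
The involution $\alpha\beta$ acts freely. Let $Z_s$ be the quotient and
$q:Z_s\to C$ be the projection. For a local system $\bL$ on $C$, we set
\[
H^j_s(\bL)=H^j(Z_{s,\kbar},q^*(\eta\otimes\bL)).
\]
Thus $H_s=H^r_s(\bQ_p)$ is the part of $H^r(X_{s,\kbar},\bQ_p)$ on which
$\alpha\beta=-1$. It is the orthogonal sum of the two eigenspaces of $\beta$:
\[
H_s=H^+\oplus H_s^-.
\]
Here $H^+$ is the anti-invariant part of the $r$-th cohomology of $Y$, which
is independent of $s$, and $H_s^-$ is a direct summand of the $r$-th
cohomology of $X_s/\alpha$.

Let $C_i^\circ$ be the complement of the zeros and poles of $y_i$. The
formula $y=y_1\cdots y_r$ makes $\prod_iC_i^\circ$ a Galois \'etale cover of
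an open subscheme of $Y$. The part of the cohomology of $\prod_iC_i^\circ$
which is anti-invariant in every factor is $M$, with or without compact
support. Hence the push-forward embeds $M$ in $H^+$ as a non-degenerate
subspace. This embedding is given by an algebraic correspondence. An element
of $H^+$ is orthogonal to $M$ if and only if its pull-back to
$\prod_iC_i^\circ$ is zero.

\begin{lem}\label{ordinary}
Let $g\geq 1$. After a finite unramified extension of $K$, we can choose the
reduction of $f$ so that $C$ and $X_1/\alpha$ have ordinary special fibers.
\end{lem}
\begin{proof}
We use the following results of Illusie (\cite[Section 1]{Il}). Ordinarity is
an open condition in proper smooth families. It is preserved by projective
bundles and by blow-ups along ordinary centers. Finally, the generic fiber of
a proper semi-stable family in characteristic $p$ is ordinary if the
components of the special fiber and all their intersections are smooth and
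ordinary.

We work over $\bar{k}$. The varieties $P'$ and $P$ and all their boundary
strata are ordinary, since they arise from products of projective lines by
the two operations above. Considering the fiber of $P'$ over $0$, we see that
the general fiber of $t$ is ordinary. Choose a monic polynomial $f_0$ with
$g$ distinct non-zero roots over which the fibers of $t$ are smooth and
ordinary, and put $f=f_0^2+\varepsilon$. Then the varieties
$P\times_{\bP^1}C'$ form a semi-stable family near $\varepsilon=0$. Its
special fiber consists of two copies of $P$ meeting along $g$ ordinary fibers
of $t$, so its general member is ordinary. At the same time $C$ degenerates
to a rational curve with $g$ nodes, so it is also ordinary for general
$\varepsilon$.
\end{proof}

Let $R$ be $\bZ/p^n\bZ$ or a field of characteristic zero. We say that a
local system of finite free $R$-modules on $C_{\kbar}$ is \emph{unipotent} if
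its composition factors are constant. The next lemma applies to any $s$ for
which $X_{s,\kbar}$ is smooth, and equally to singular cohomology over $\bC$.

\begin{lem}\label{exact}
The functor $H^j_s$ is exact on unipotent local systems, and the length of
$H^j_s(\bL)$ is the rank of $\bL$ times the length of $H^j_s(R)$.
\end{lem}
\begin{proof}
Put $\cR^j=\eta\otimes R^jq_*R$. On a dense open subset of $C$, the sheaf
$R^jq_*R$ is the pull-back of $R^jt_*R$ by the double cover $t=s^2\xi$. If
$\cR^j$ had a constant composition factor there, then $R^jt_*R$ would have
the quadratic character defined by $\sqrt{\xi}$ or by $\sqrt{f(\xi)}$ as a
composition factor. The first is impossible, since $P'$ is semi-stable at
$t=0$ and so the local monodromy there is unipotent. The second is
impossible, since $t$ is smooth over the roots of $f(t/s^2)$.

It follows that $H^2(C_{\kbar},\cR^j\otimes\bL)=0$ and
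$H^0(C_{\kbar},\cR^j\otimes\bL)=H^0(C_{\kbar},\cR_0^j\otimes\bL)$, where
$\cR^j_0\subseteq\cR^j$ is the subsheaf of sections with finite support. Thus
this $H^0$ has the two properties of the lemma. So does
$H^1(C_{\kbar},\cR^j\otimes\bL)$, by the long exact sequence and the Euler
characteristic formula in characteristic zero. We conclude by the exact
sequence
\[
0\to H^1(C_{\kbar},\cR^{j-1}\otimes\bL)\to H^j_s(\bL)\to
H^0(C_{\kbar},\cR^j\otimes\bL)\to0
\]
coming from the Leray spectral sequence.
\end{proof}

\begin{prop}\label{twist}
Let $\bL$ be a lisse $\bQ_p$-sheaf on the $\okey$-scheme $C$ which is
unipotent on $C_{\kbar}$. Then $H^r_s(\bL)$ is approximable for any
$s\in1+p\okey$.
\end{prop}
\begin{proof}
Let $\bL^\circ$ be a lattice in $\bL$, and let $p^c$ kill the torsion of
$H_s^j(\bZ_p)$ for every $j$. Fix $n$. After a finite unramified extension,
$\bL^\circ/p^n$ is trivialized by a finite \'etale Galois cover
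$\varpi:\tilde{C}\to C$ whose group is a $p$-group. The space
$H^r_s(\varpi_*\bQ_p)$ is a direct summand of the cohomology of the smooth
projective scheme $X_s\times_C\tilde{C}$, so it is killed by $\fa$.

The length of $H^j_s(\bZ/p^\nu\bZ)$ is an affine function of $\nu$ for
$\nu\geq c$. By Lemma \ref{exact}, so is the length of
$H^j_s(\varpi_*\bZ/p^\nu\bZ)$. By the universal coefficient sequence, this
means that $p^c$ also kills the torsion of $H^j_s(\varpi_*\bZ_p)$ for every
$j$. The same sequence now shows that $p^{2c}\fa$ kills
$H^r_s(\varpi_*\bZ/p^n\bZ)$.

The sheaf $\bL^\circ/p^n$ embeds in a sum of copies of $\varpi_*\bZ/p^n\bZ$,
with a cokernel which is free over $\bZ/p^n\bZ$. By Lemma \ref{exact},
$p^{2c}\fa$ kills $H^r_s(\bL^\circ/p^n)$. Since $c$ is independent of $n$,
the proposition follows by passing to the limit.
\end{proof}

Finally, we will impose the following condition on the generic fiber.
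\begin{itemize}
\item[(G)] The critical points $c_i$ of each $h_i$ are simple, and the
numbers $h_1(c_1)\cdots h_r(c_r)/b$, where $b$ is a root of $f$, are distinct
for distinct tuples $(c_1,\ldots,c_r,b)$.
\end{itemize}
This is a Zariski open condition on $(h_1,\ldots,h_r,f)$. It is non-empty,
since by the Riemann existence theorem the critical values of a general
rational function can be moved independently. Hence it can be achieved by an
arbitrarily small $p$-adic perturbation.

\section{Monodromy}\label{monodromy}

In this section, we consider the construction of Section \ref{construction}
over $\bC$, assume (G), and use singular cohomology with complex
coefficients.

Changing the signs of $z$ and $w$ identifies $X_s$ with $X_{-s}$, compatibly
with $\alpha$, $\beta$ and the maps to $Y$ and $C$. Thus the families $X_s$
and $Z_s$ descend to the line $\bC^\times$ with coordinate $u=s^2$. The total
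space of the latter family is smooth. The critical points of $u$ on it lie in
the open part where
\[
u=h_1(x_1)\cdots h_r(x_r)/\xi,
\]
and they are the tuples $(c_1,\ldots,c_r,b)$ of (G). They are non-degenerate
and have distinct values.

Let $\Gamma$ be the fundamental group of $\bC^\times$ minus the critical
values, based at $u=1$. We drop the index $s=1$ and write
$H(\bL)=H^r_1(\bL)$. The group $\Gamma$ acts on $H(\bL)$ for any local system
$\bL$ on $C$. It acts trivially on $H^+$, and semisimply on $H$ by
\cite[Th\'eor\`eme 4.2.6]{De}. If $\gamma$ is a simple loop around a critical
value and $\delta$ is the corresponding vanishing sphere, the
Picard--Lefschetz formula gives
\begin{equation}\label{PL}
(\gamma-1)m=\pm\delta_*\delta^*m\qquad(m\in H(\bL)).
\end{equation}
We also write $\delta$ for the class in $H$, defined up to sign, and let
$H_{\van}$ be the span of these classes. By \eqref{PL}, it is orthogonal to
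$H^+$ and to any $\Gamma$-stable complement of $H_{\van}$. Hence
$H_{\van}\subseteq H^-$ and $H=H_{\van}\oplus H_{\van}^{\perp}$.

\begin{lem}\label{irred}
The representation $H_{\van}$ is irreducible and occurs in $H$ with
multiplicity one.
\end{lem}
\begin{proof}
Say that two critical points are linked if they have vanishing classes with
non-zero pairing. We claim that any two critical points are joined by a chain
of linked ones. It suffices to treat two points which differ in only one
coordinate. Let $h$ be the corresponding function, either $h_i$ on $\bP^1$ or
$\xi^{-1}$ on $C$.

The data satisfying (G) form a connected space, if we allow all rational
functions $h_i$ of the given degrees with simple zeros and poles. Linking is
unchanged along a path in this space. By composing $h_i$ with a M\"obius
transformation or by moving the roots of $f$, we may therefore assume that
the critical values of $h$ in $\bC^\times$ lie in a very small disc $\Delta$.
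The surface $h^{-1}(\Delta)$ is connected. On its product with a ball around
the other coordinates, we can write $\log u$ as the sum of $\log h$, a
constant and a non-degenerate quadratic form. The local system $\eta$ is
trivial there.

Choose paths in $\Delta$ from a base point to the critical values, which
leave the base point in distinct directions and do not meet again. Each path
lifts to an arc in $h^{-1}(\Delta)$ through the critical point, joining two
points over the base point. These arcs are the edges of a connected graph on
$\deg h$ vertices. The vanishing spheres lie over the arcs, and two of them
meet transversally in one point over each common end point and nowhere else
(compare \cite[Section 2.8]{AGV}). If $\deg h\geq3$, any two edges are joined
by a chain in which consecutive edges have exactly one common vertex. If
$\deg h=2$, any two of the spheres meet in two points. The covering
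involution of $h$ exchanges these points and reverses the orientations of
both spheres, so the intersection number is $\pm2$. This proves the claim. In
particular, no vanishing class is zero.

A non-zero subrepresentation of $H_{\van}$ pairs non-trivially with some
vanishing class, so it contains this class by \eqref{PL}. It then contains
all the vanishing classes of the same critical point, and by the claim all
the others. Thus $H_{\van}$ is irreducible. The loops $\gamma$ act
non-trivially on it and trivially on $H_{\van}^\perp$, which gives the last
assertion.
\end{proof}

A class $a\in H^1(C,\bC)$ defines an extension $\bL_a$ of $\bC$ by $\bC$. By
Lemma \ref{exact}, $H(\bL_a)$ is an extension of $H$ by $H$. Let
$\epsilon(a)\in H^1(\Gamma,\End(H))$ be its class, which is linear in $a$.
For $n\in H^+$, let $\kappa(n,a)\in H^1(\Gamma,H_{\van})$ be the projection
of $\epsilon(a)n$.

\begin{lem}\label{cocycle}
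Let $a_1,\ldots,a_m\in H^1(C,\bC)$ be linearly independent and
$n_1,\ldots,n_m\in H^+$. If $\sum_j\kappa(n_j,a_j)=0$, then every $n_j$ is
orthogonal to $M$.
\end{lem}
\begin{proof}
Let $0\to\bC\to\bL\to\bC^m\to0$ be the extension defined by the $a_j$. By
assumption, $(n_j)_j\in H^{\oplus m}$ has a lift $\tilde{n}\in H(\bL)$ such
that $(\gamma-1)\tilde{n}\in H_{\van}^\perp$ for all $\gamma\in\Gamma$. Let
$\gamma$ and $\delta$ be as in \eqref{PL}. Since $\delta^*n_j=0$, the class
$\delta^*\tilde{n}$ has coefficients in the subsheaf $\bC$ of $\bL$. Thus
$(\gamma-1)\tilde{n}$ is the corresponding multiple of the non-zero class
$\delta\in H_{\van}$. It follows that $\delta^*\tilde{n}=0$.

Let $\mathcal{Z}$ be the total space of the family over a large disc in the
universal cover of $\bC^\times$. Up to homotopy, it is obtained from the
fiber by attaching $(r+1)$-cells along vanishing spheres. Hence $\tilde{n}$
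extends to $\mathcal{Z}$. Extensions of classes of degree $r$ are unique, so
its components in the quotient $\bC^m$ are the pull-backs of the $n_j$ from
$Y$. They are therefore killed by the connecting map. In other words, we have
\begin{equation}\label{cup}
\sum_ja_j\cup n_j=0
\end{equation}
on the double cover $\mathcal{X}$ of $\mathcal{Z}$ formed by the $X_s$.

Take loops $\ell_i$ in $C_i^\circ$ and $\ell$ in $B\setminus\{z=0,\infty\}$
along which $y_i$ and $z$ have winding number zero. Such loops represent all
the homology classes of $C_i$ and $B$, since we can correct the winding
number by a small circle around a simple zero. The function
$s=y_1\cdots y_r/z$ has a logarithm on the torus
$\ell_1\times\cdots\times\ell_r\times\ell$. Thus this torus maps to
$\mathcal{X}$ if the disc is large enough, and \eqref{cup} gives
\[
\sum_j\langle a_j,\ell\rangle
\langle n_j,\ell_1\times\cdots\times\ell_r\rangle=0.
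\]
The $a_j$ remain linearly independent on $B$. Hence each $n_j$ vanishes on
all the products $\ell_1\times\cdots\times\ell_r$. Its pull-back to
$\prod_iC_i^\circ$, which lies in $\bigotimes_iH^1(C_i,\bC)$, is then zero.
\end{proof}

Now let $\bL$ be a local system on $C$ with an increasing filtration whose
graded pieces, indexed by $0,\ldots,2l$, are constant of rank one. Suppose
that the classes $a_1,\ldots,a_{2l}$ of the extensions between consecutive
pieces are linearly independent. Then $H(\bL)$ is filtered with graded pieces
$H^{(j)}\simeq H$. We write $M^{(j)}$ for the copy of $M$ in $H^{(j)}$ and put
\[
\mathbf{M}=\bigoplus_{j\text{ even}}M^{(j)},\qquad
\mathbf{M}'=\bigoplus_{j\text{ even}}(M^{(j)})^\perp\oplus
\bigoplus_{j\text{ odd}}H^{(j)}.
\]
Let $G$ be the Zariski closure of the image of $\Gamma$ in $GL(H(\bL))$, and
$U$ be the kernel of its action on $\bigoplus_jH^{(j)}$. We filter the Lie
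algebra $\mathfrak{u}$ of $U$ by the amount by which an element lowers the
filtration of $H(\bL)$. Then $\gr\,\mathfrak{u}$ is a graded Lie algebra of
endomorphisms of $\mathbf{M}\oplus\mathbf{M}'$.

\begin{prop}\label{Lie}
The Lie algebra $\gr\,\mathfrak{u}$ has a graded subalgebra $\mathfrak{n}$
which preserves $\mathbf{M}$ and $\mathbf{M}'$ and whose image in
$\End(\mathbf{M})$ is $\bigoplus_{i<j}\Hom(M^{(2j)},M^{(2i)})$.
\end{prop}
\begin{proof}
Put $\mathfrak{h}=\bigoplus_j\Hom(H^{(j)},H^{(j-1)})$ and
$\epsilon=(\epsilon(a_j))_j\in H^1(\Gamma,\mathfrak{h})$. This class is
represented by an algebraic cocycle on $G$ whose restriction to $U$ has image
$\gr^1\mathfrak{u}$. Coboundaries vanish on $U$, and $G/U$ is reductive.
Hence $\gr^1\mathfrak{u}$ is the smallest subrepresentation of $\mathfrak{h}$
modulo which $\epsilon$ is zero.

The involution $\beta$ induces the hyperelliptic involution on $C$, which
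sends $a$ to $-a$. Thus $\epsilon(a)$ anticommutes with $\beta$. By
Poincar\'e duality and $\bL_a^\vee\simeq\bL_{-a}$, it is also self-adjoint.
Therefore $\epsilon$ has coefficients in $\bigoplus_j\mathfrak{p}$, where
\[
\mathfrak{p}=\{x+x^*\mid x\in\Hom(H^+,H^-)\}\simeq\Hom(H^+,H^-)
\]
and $x^*$ denotes the adjoint. By semisimplicity, $\gr^1\mathfrak{u}$ is the
intersection of the kernels of those equivariant maps $\lambda$ from
$\bigoplus_j\mathfrak{p}$ to irreducible representations which satisfy
$\lambda_*\epsilon=0$.

We regard $\Hom(M,H_{\van})$ as a subspace of $\Hom(H^+,H^-)$ by the
orthogonal projection to $M$. Any such $\lambda$ vanishes on
$\bigoplus_j\Hom(M,H_{\van})$. This is clear if its target is not isomorphic
to $H_{\van}$. Otherwise, by Lemma \ref{irred}, there exist $n_j\in H^+$ such
that $\lambda((x_j)_j)$ is the projection of $\sum_jx_j(n_j)$ to $H_{\van}$.
Then $\lambda_*\epsilon=\sum_j\kappa(n_j,a_j)$, and Lemma \ref{cocycle}
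applies.

Hence, for any $j$ and any $x\in\Hom(M,H_{\van})$, the map
$x+x^*:H^{(j)}\to H^{(j-1)}$ belongs to $\gr^1\mathfrak{u}$. Its commutator
with $x'+x'^*:H^{(j-1)}\to H^{(j-2)}$ is, up to sign,
\[
x'^*x+x'x^*:H^{(j)}\to H^{(j-2)}.
\]
This map respects the decomposition $H=M\oplus M^\perp$ and induces $x'^*x$
on $M$. Since $H_{\van}$ is non-zero and non-degenerate, the maps $x'^*x$
span $\End(M)$. We take for $\mathfrak{n}$ the subalgebra generated by these
commutators for even $j$.
\end{proof}

\section{A method of Lawrence and Venkatesh}

In this section, we return to $K$ and transfer Proposition \ref{Lie} to
Galois representations. Fix $l\geq 1$ and $g\geq2l$. We choose $f$ as in
Lemma \ref{ordinary} and assume (G).

\begin{lem}\label{system}
For some finite extension $E$ of $\bQ_p$, there exists a lisse $E$-sheaf
$\bL$ on the $\okey$-scheme $C$ with an increasing filtration such that
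\begin{itemize}
\item the graded pieces are unramified characters $\psi_0,\ldots,\psi_{2l}$
of $G_K$, whose Frobenius eigenvalues are Weil numbers of distinct weights,
\item the classes $a_1,\ldots,a_{2l}\in H^1(C_{\bar{k}},E)$ of the extensions
between consecutive pieces are linearly independent.
\end{itemize}
\end{lem}
\begin{proof}
It is enough to construct $\bL$ on the special fiber. Let $\Pi$ be the
maximal pro-$p$ quotient of $\pi_1(C_{\bar{k}})$, based at the rational point
$\xi=0$. It is a free pro-$p$ group by a theorem of Shafarevich, and its rank
is $g$ since $C_{\bar{k}}$ is ordinary. Let $J$ be the augmentation ideal of
$\bZ_p[[\Pi]]\otimes E$. The arithmetic Frobenius acts semisimply on $J/J^2$,
and its eigenvalues $\mu_1,\ldots,\mu_g$ are $p$-adic units and Weil numbers
of weight one. We take $E$ to contain them. The eigenvalues on $J^2/J^{2l+1}$
have higher weights, so an eigenbasis of $J/J^2$ lifts to eigenvectors
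$T_1,\ldots,T_g$ in $J/J^{2l+1}$. They identify
$(\bZ_p[[\Pi]]\otimes E)/J^{2l+1}$ with a truncated free associative algebra.

Let $e_0,\ldots,e_{2l}$ be the standard basis of $E^{2l+1}$. For $j\leq 2l$,
let $T_j$ send $e_j$ to $e_{j-1}$ and kill the other basis vectors. Let the
remaining $T_j$ act as zero, and let the Frobenius act on $e_j$ by
$(\mu_1\cdots\mu_j)^{-1}$. This defines a continuous representation of
$\Pi\rtimes\hat{\bZ}$ with the required properties.
\end{proof}

Let $(D_{\mathbf{M}},F_{\mathbf{M}})$ be the filtered $\varphi$-module of
$\bigoplus_{j=0}^{l}M\otimes\psi_{2j}$. We call an automorphism of a direct
sum \emph{unitriangular} if its difference with the identity maps each
summand into the sum of the preceding ones.

\begin{prop}\label{key}
Let $K'$ be a finite unramified extension of $K$ and $\rho$ be a
unitriangular $K'\otimes_{\bQ_p}E$-linear automorphism of
$D_{\mathbf{M},K'}$. Then $V(D_{\mathbf{M}},\rho F_{\mathbf{M}})$ is
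approximable.
\end{prop}
\begin{proof}
All the assumptions are preserved by the base change, so we may suppose
$K'=K$.

The sheaf $\bL$ is associated to a unit-root $F$-isocrystal. This gives an
algebraic vector bundle with connection $\mathcal{E}$ on $C_K$. By the
crystalline comparison theorem with coefficients (\cite{Fa},
\cite[Theorem B]{GR}), the representations $H^r_s(\bL)$ for $s\in1+p\okey$
are crystalline and have the same underlying $\varphi$-module $D$. The
filtration $F_s$ of $D_K$ is the Hodge filtration of
$H^r_{\mathrm{dR}}(Z_s,q^*(\eta\otimes\mathcal{E}))$, transported to $s=1$ by
the Gauss--Manin connection.

By Lemma \ref{exact}, $H^r_s(\bL)$ is a successive extension of the
$H_s\otimes\psi_j$. Their Frobenius eigenvalues have distinct weights
(\cite{KM}), so $D$ is canonically the direct sum of the corresponding
$\varphi$-modules $D^{(j)}$. The summands $M$ and $H^+\cap M^\perp$ of $H_s$
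do not depend on $s$. The summand $H_s^-$ is ordinary by Lemma \ref{ordinary}
and \cite[Section 9]{BK}. That is, its flag by increasing slopes has
admissible graded pieces, and the Hodge filtration of the piece of slope $i$
has the single jump $i$. Hence we obtain a flag of $D$ on whose graded pieces
the filtration $F_s$ is admissible and independent of $s$. Let $\fF$ be the
corresponding variety of Lemma \ref{family}. By Proposition \ref{twist}, we
have $F_s\in\fF^{\fa}(E)$ for all $s\in1+p\okey$.

Fix an embedding of fields $E\to\bC$. Then $D_K\otimes_E\bC$ is a direct sum
indexed by the $\bQ_p$-embeddings $\sigma:K\to\bC$. The $\sigma$-component is
the space $H(\bL_\sigma)$ of Section \ref{monodromy} for the family obtained
by $\sigma$, where $\bL_\sigma$ is the local system of horizontal sections of
the $\sigma$-component of $\mathcal{E}$. Its consecutive extension classes
are linearly independent, because
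$H^1(C_{\bar{k}},\bQ_p)\otimes\breve{K}$ embeds in
$H^1_{\mathrm{dR}}(C_{\breve{K}})$ as the unit-root part. Thus Proposition
\ref{Lie} applies. We write $G_\sigma$, $U_\sigma$, $\mathfrak{u}_\sigma$ and
$\mathfrak{n}_\sigma$ for the resulting objects.

We claim that
\begin{equation}\label{orbit}
\Bigl(\prod_\sigma U_\sigma\Bigr)F_1\subseteq\fF^{\fa}(\bC).
\end{equation}
The argument is that of \cite[Lemmas 3.1 and 3.2]{LV}. Take an equation of
the closure of $\fF^\fa$ in the flag variety. Its value at $F_s$ is a
convergent power series in the coordinates of $s-1$ with respect to a
$\bQ_p$-basis of $K$. It vanishes for all $s$ near $1$, so it is zero as a
formal series. Over $\bC$, a linear change of variables replaces these
coordinates by independent variables $\sigma(s)-1$. The $\sigma$-component of
$F_s$ then becomes the Taylor series of the complex period map for $\sigma$,
as both are defined by the same connection. Hence the equation vanishes on
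the product of the germs of the complex period maps. By analytic continuation
in each variable, it vanishes on the product of the monodromy orbits, and
thus on $(\prod_\sigma G_\sigma)F_1$. Since $\prod_\sigma U_\sigma$ preserves
$\fF(\bC)$, the claim follows.

Let $\lambda(c)$ act on $D^{(j)}$ by $c^{-j}$. For $c\in E^\times$, this is
an automorphism of the data defining $\fF$, so it preserves $\fF^\fa$. By
density, the same holds for $c\in\bC^\times$. As $c\to0$, the filtration
$\lambda(c)F_1$ tends to the direct sum $F^{\gr}$ of the filtrations induced
on the graded pieces $D^{(j)}$. Let $\nu=\sum_{i\geq1}\nu_i$ be an element of
$\prod_\sigma\mathfrak{n}_\sigma$ with its homogeneous components, and lift
each $\nu_i$ to an element $\tilde{\nu}_i$ of
$\prod_\sigma\mathfrak{u}_\sigma$ which lowers the filtration by $i$. By
\eqref{orbit}, the closed set $\fF^\fa(\bC)$ contains
\[
\lim_{c\to0}\lambda(c)\exp\Bigl(\sum_ic^{-i}\tilde{\nu}_i\Bigr)F_1
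=\exp(\nu)F^{\gr}.
\]
By Proposition \ref{Lie}, we can choose $\nu$ so that $\exp(\nu)$ induces
$\rho$ on $D_{\mathbf{M},K}\otimes_E\bC$. Then $\exp(\nu)F^{\gr}$ is the
direct sum of $\rho F_{\mathbf{M}}$ and a filtration of the complementary
summand. By Lemma \ref{family}, the fiber of $\cV$ at this point has
$V(D_{\mathbf{M}},\rho F_{\mathbf{M}})\otimes_E\bC$ as a direct summand.
Hence the latter is killed by $\fa$.
\end{proof}

\section{Geometric realization}

In this section, we prove the results stated in the introduction. By Lemma
\ref{ann}, Theorem \ref{general} is a consequence of the following.

\begin{thm}\label{inertia}
Let $M$ be as in Theorem \ref{general}. A crystalline representation $V$ of
$I$ is approximable if all its composition factors are composition factors of
$M|_I$.
\end{thm}
\begin{proof}
Let $(D_M,F_M)$ be the filtered $\varphi$-module of $M$ over $\breve{K}$. We
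may assume that $V$ has length $l+1\geq 2$. Write its composition factors as
quotients $D_j'/D_j''$ of admissible subobjects of $D_M$, for $0\leq j\leq l$.
Since $\varphi$-modules over $\breve{K}$ are semisimple, the filtered module
of $V$ is obtained from $\bigoplus_jD_j'/D_j''$ by applying a unitriangular
automorphism to the filtration. Lift it to a unitriangular automorphism
$\rho$ of $D_{M,\breve{K}}^{\oplus(l+1)}$ which preserves $\bigoplus_jD_j'$
and $\bigoplus_jD_j''$. Then $V$ is a subquotient of
\[
\tilde{V}=V(D_M^{\oplus(l+1)},\rho F_M^{\oplus(l+1)}),
\]
and it suffices to show that $\tilde{V}$ is approximable.

After a finite unramified extension, we factor $F_i=P_iQ_i$ as in Section
\ref{construction}, so that $C_i$ is the curve defined by $h_i=P_i/Q_i$. We
choose the reduction of $f$ by Lemma \ref{ordinary}, and $E$ and $\psi_j$ by
Lemma \ref{system}. These choices depend only on the special fibers.

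Suppose first that (G) holds for some lift $f$. The characters $\psi_j$ are
trivial on $I$. Thus $(D_{\mathbf{M}},F_{\mathbf{M}})$ becomes isomorphic to
$(D_M,F_M)^{\oplus(l+1)}\otimes E$ over $\breve{K}$, summand by summand. The
union of the finite unramified extensions of $K$ is dense in $\breve{K}$.
Hence $\rho\otimes1$ is a limit of automorphisms to which Proposition
\ref{key} applies, and $\tilde{V}\otimes E$ is approximable by Lemma
\ref{limit}.

In general, $(h_i)_i$ is a limit of tuples with the same reduction for which
(G) can be satisfied. They have the same $\varphi$-module $D_M$, and their
Hodge filtrations tend to $F_M$. We conclude by applying Lemma \ref{limit}
once more.
\end{proof}

Suppose that $e=1$ and put $W=W(\bar{k})$. For a sequence
$\mathbf{i}=(i_j)_{j\in\bZ/d\bZ}$ of non-negative integers, let
$N(\mathbf{i})$ be the free $W$-module with basis $(e_j)_{j\in\bZ/d\bZ}$. We
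let $\Fil^i$ be spanned by the $e_j$ with $i_j\geq i$ and put
$\varphi(e_j)=p^{i_j}e_{j+1}$. Then $N(\mathbf{i})[1/p]$ is admissible. Let
$V(\mathbf{i})$ be the associated representation of $I$.

\begin{cor}\label{CM}
Suppose that $e=1$. A crystalline representation of $I$ is approximable if it
is a successive extension of representations $V(\mathbf{i})$ with
$0\leq i_j\leq r$.
\end{cor}
\begin{proof}
Replacing the period $d$ by a multiple replaces $V(\mathbf{i})$ by a direct
sum of copies of itself. Thus we may use a common period $d\geq2$. Write
$\mathbf{i}=\mathbf{i}^{1}+\cdots+\mathbf{i}^{r}$, where each
$\mathbf{i}^{\nu}$ takes values in $\{0,1\}$. The vectors
$e_j\otimes\cdots\otimes e_j$ exhibit $N(\mathbf{i})$ as a direct summand of
$\bigotimes_\nu N(\mathbf{i}^{\nu})$. By Theorem \ref{inertia}, it is enough
to find the composition factors of all the $V(\mathbf{i})$ with
$i_j\in\{0,1\}$ in the first cohomology of the curve
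\[
y^2=x^m-1,\qquad m=p^d-1.
\]

Under the action of $\mu_m$ on $x$, the crystalline cohomology of this curve
over $\breve{K}$ is the sum of lines indexed by $a\in\bZ/m\bZ$ with
$2a\neq0$. The Frobenius sends the line $a$ to the line $pa$. The subspace
$\Fil^1$ is spanned by the forms $x^{a-1}dx/y$, so it is the sum of the lines
with $0<a<m/2$. Hence the sum of the lines $p^ja$ has the same composition
factors as $N(\mathbf{i})[1/p]$, where $i_j=1$ if and only if the fractional
part of $p^ja/m$ is less than $1/2$. The two constant sequences arise from
$a=\pm1$. Any other sequence arises by taking the $(j+1)$-st digit of the
periodic base $p$ expansion of $a/m$ to be $0$ if $i_j=1$, and $p-1$ if
$i_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (2)$\Rightarrow$(3) follows from the injection
$H^r(X_{\kbar},\bZ_p)/p^n\to H^r(X_{\kbar},\bZ/p^n\bZ)$. Recall that, for
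$e=1$ and $r\leq p-2$, the torsion crystalline representations are the
essential image of an exact and fully faithful functor on the category of
finite length Fontaine--Laffaille modules with jumps in $\{0,\ldots,r\}$.
This image contains $H^r(X_{\kbar},\bZ/p^n\bZ)$ for any proper smooth $X$
(\cite{FL}, \cite{FM}; see \cite[Section 3]{BM}). This gives
(3)$\Rightarrow$(1).

Suppose (1), and let $N$ be the Fontaine--Laffaille module of $T|_I$ over
$W$. We claim that $N$ is a quotient of a strongly divisible lattice
$\hat{N}$ which is a successive extension of lattices $N(\mathbf{i})$ with
$0\leq i_j\leq r$. The simple Fontaine--Laffaille modules over $W$ are of the
form $N(\mathbf{i})/p$ (\cite[Section 4]{FL}). By induction on the length, we
may therefore assume that there is an exact sequence
\[
0\to N'\to N\to N(\mathbf{i})/p\to0
\]
and that a surjection $\hat{N}'\to N'$ has been found. Lift $e_j$ to
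$\tilde{e}_j\in\Fil^{i_j}N$, and write
$\varphi_{i_j}(\tilde{e}_j)=\tilde{e}_{j+1}+n_j$ with $n_j\in N'$, where
$\varphi_i$ denotes the divided Frobenius. Lift $n_j$ to
$\hat{n}_j\in\hat{N}'$. We give $\hat{N}=\hat{N}'\oplus N(\mathbf{i})$ the
direct sum filtration and set $\varphi_{i_j}(e_j)=e_{j+1}+\hat{n}_j$. Then
$\hat{N}$ is strongly divisible, and $e_j\mapsto\tilde{e}_j$ extends the
given map to a surjection $\hat{N}\to N$. This proves the claim.

The crystalline representation associated to $\hat{N}[1/p]$ is approximable
by Corollary \ref{CM}, and $T|_I$ is a subquotient of it. Now (2) follows
from Lemma \ref{ann}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{ann}, we have to show that $V$ is approximable, so we may make
a finite unramified extension. For (1), we apply Theorem \ref{inertia} to
curves $C_i$ of genus one with ordinary reduction.

For (2), let $R$ be the integral domain of the irreducible component in
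question, and $\mathfrak{m}$ be the maximal ideal of $R[1/p]$ given by the
sum of characters. The representations over $R[1/p]/\mathfrak{m}^n$ are
crystalline (\cite{Ki}) and are successive extensions of these characters. A
crystalline character over an absolutely unramified field, regarded as a
$\bQ_p$-representation of $I$, is a sum of representations $V(\mathbf{i})$,
where the $i_j$ are its weights. By Corollary \ref{CM}, the ideal $\fa$ kills
the universal representation modulo every $\mathfrak{m}^n$. By Krull's
intersection theorem, it kills the universal representation over $R$, and
hence also $V$.
\end{proof}

\begin{rmk}\label{sharp}
Let $e=1$ and $2\leq r\leq p-2$. Write $G_K^{(j)}=G_K^{j-1}$ for Fontaine's
shift of the upper numbering of \cite{Se}. Fontaine's bound says that
$G_K^{(j)}$ acts trivially for $j>1+r/(p-1)$ on the modules of Theorem
\ref{main} which are killed by $p$. There is a non-split Fontaine--Laffaille
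extension of $\bF_p(-r)$ by $\bF_p$. Over $K(\zeta_p)$ it cuts out an
extension of degree $p$, on whose Galois group the tame inertia acts by the
$r$-th power of the cyclotomic character. The break $i$ of this extension
satisfies $1\leq i\leq p$ and $i\equiv r\bmod{(p-1)}$
(\cite[Chapitre IV]{Se}), so $i=r$. Hence $G_K^{(j)}$ acts non-trivially for
$j=1+r/(p-1)$. By Theorem \ref{main}, the bound is thus attained in the
$r$-th cohomology of an $r$-dimensional variety with good reduction.

We do not know whether the implication (1)$\Rightarrow$(2) of Theorem
\ref{main} holds for all $K$ and $r$.
\end{rmk}

\end{document}
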